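# The Consistency of $\mathfrak d(\kappa)<\mathfrak a(\kappa)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximal almost disjoint families on an uncountable regular cardinal $\kappa$. Starting from two supercompact cardinals, we obtain a model in which $\kappa$ is supercompact and $\mathfrak b(\kappa)<\mathfrak d(\kappa)<\mathfrak a(\kappa)$. This is an uncountable analog of Shelah's theorem on the consistency of $\mathfrak d<\mathfrak a$.

## 0. Introduction

We begin with a theorem of Shelah on cardinal invariants of the continuum.

**Theorem A ([Sh:700]):** It is consistent with ZFC that $\mathfrak d=\aleph_2<\mathfrak a=\aleph_3$.

The value $\aleph_2$ is optimal, since Pelayo-Gómez [Pe] recently proved that $\mathfrak d=\aleph_1$ implies $\mathfrak a=\aleph_1$.

Now let $\kappa$ be regular and uncountable. The numbers $\mathfrak b(\kappa)$ and $\mathfrak d(\kappa)$ are the least sizes of an unbounded and of a cofinal subset of $(\kappa^\kappa,\le^*)$. The number $\mathfrak a(\kappa)$ is the least size of a *mad family*, that is, a maximal almost disjoint subfamily of $[\kappa]^\kappa$ with at least $\kappa$ members. Both $\mathfrak d(\kappa)$ and $\mathfrak a(\kappa)$ are at least $\mathfrak b(\kappa)$.

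Blass, Hyttinen and Zhang [BHZ] showed that $\mathfrak d(\kappa)=\kappa^+$ implies $\mathfrak a(\kappa)=\kappa^+$, and Raghavan and Shelah [RaSh2] weakened the assumption to $\mathfrak b(\kappa)=\kappa^+$. These results leave open whether $\mathfrak a(\kappa)\le\mathfrak d(\kappa)$ is a theorem of ZFC. Even the consistency of the weaker inequality $\mathfrak b(\kappa)<\mathfrak a(\kappa)$ is asked in [RaSh1, Question 29] and [FiSo, Problem 4.1]. We prove that the analog of Theorem A holds.

**Theorem B:** (A) implies (B), where:

A. $\kappa<\rho$ are supercompact, $\rho<\mu<\lambda$ are regular, $\lambda^{<\lambda}=\lambda$, and there is no inaccessible cardinal in $(\rho,\lambda]$.

B. In some forcing extension preserving all cofinalities $\ge\kappa$, the cardinal $\kappa$ is supercompact and
$$\mathfrak b(\kappa)=\rho<\mathfrak d(\kappa)=\mu<\mathfrak a(\kappa)=2^\kappa=\lambda .$$

**Corollary C:** If the existence of two supercompact cardinals is consistent, then so is $\mathfrak d(\kappa)<\mathfrak a(\kappa)$ for a regular uncountable $\kappa$.

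Our argument does not treat successor cardinals, or the configuration $\mathfrak b(\kappa)=\mathfrak d(\kappa)<\mathfrak a(\kappa)$.

The proof of Theorem A does not lift directly. It adds dominating functions along an ill-founded order, whereas eventual strict domination on $\kappa^\kappa$ is well-founded. We therefore give each coordinate of our forcing two indices: a *rank* below $\rho$, and a *location* in a highly saturated linear order of cofinality $\mu$. An almost disjoint family of size at least $\mu$ has many members with the same ranks, and these can be averaged by moving locations.

A family of size less than $\mu$ needs another argument. Its locations are bounded, and we destroy its maximality by a coordinate placed beyond them. This coordinate has a fixed rank, but must make promises about coordinates of all ranks. For this reason our forcing is not an iteration. All coordinates move on a common clock of length $\kappa$, and a condition may restrict any coordinate in terms of the past moves of the others. We only require *fairness*: each coordinate must get enough legal moves when the coordinates that are not below it stand still.

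Several ingredients come from earlier work. Adding dominating functions along a well-founded partial order goes back to Hechler [He], and for uncountable $\kappa$ to Cummings and Shelah [CuSh:541]. The averaging of names in Section 4 is adapted from [Sh:700]. We fill the index set with copies of every small configuration, so that partial isomorphisms extend to automorphisms; this device is used in [Sh:1126] and [HwSh:1204, 2.19 and 3.5]. Claim 5.2 gives a form of Luzin's inseparability property inside a mad family, and should be compared with Dow's theorem that under PFA every mad family on $\omega$ has a Luzin subfamily [Do].

Section 1 describes the coordinates, and Section 2 develops the forcing. Section 3 computes $\mathfrak b(\kappa)$ and $\mathfrak d(\kappa)$. Sections 4 and 5 deal with large and small almost disjoint families, respectively.

**Notation and conventions D:** We write $q\le p$ when $q$ is stronger than $p$. The relations $\le^*$ and $\subseteq^*$ allow fewer than $\kappa$ exceptions. "Inaccessible" means strongly inaccessible, and $\gamma^{\rm in}$ is the least inaccessible above $\gamma$. Filters may be improper unless we say otherwise.

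**Fact E:** We use the following standard results.

1. ([La]) If $\kappa$ is supercompact, then after a $\kappa$-c.c. forcing of size $\kappa$, it is supercompact and remains so in every $(<\kappa)$-directed closed extension. For any regular $\kappa_0<\kappa$, this preparation may be taken $(<\kappa_0)$-directed closed.
2. (The argument of [LeSo].) Forcing of size less than $\rho$ preserves the supercompactness of $\rho$.
3. (Cf. [Ma].) Let $\rho$ be supercompact, $\chi>\rho$ regular and $z\in H(\chi)$. There is $\mathcal N\prec H(\chi)$ of size less than $\rho$ such that $z\in\mathcal N$, $\theta=\mathcal N\cap\rho$ is inaccessible, $\mathcal N^{<\theta}\subseteq\mathcal N$, and the transitive collapse of $\mathcal N$ is $H(\bar\chi)$ for some $\bar\chi$.

For (3), if $j$ witnesses $|H(\chi)|$-supercompactness, then $j[H(\chi)]$ is such a model for $j(\rho),j(\chi),j(z)$ in the target of $j$.

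## 1. Basic definitions, hypotheses and facts

**Hypothesis 1.0:** From now on $\kappa,\rho,\mu,\lambda$ satisfy clause (A) of Theorem B, and the supercompactness of $\kappa$ is indestructible by $(<\kappa)$-directed closed forcing.

### Levels

**Definition 1.1:** Let $\Lambda$ be the ordered sum of $\mu$ copies of the saturated dense linear order without endpoints of size $\lambda$. The set of *levels* is $T=\Lambda\times[\kappa,\rho)$, ordered by
$$(m,\gamma)<(m',\gamma')\iff m\le m'\text{ and }\gamma<\gamma'.$$
We call $m$ the *location* and $\gamma$ the *rank* of $(m,\gamma)$.

**Observation 1.2:** A) $\Lambda$ has cofinality $\mu$. Any fewer than $\rho$ levels have a strict upper bound, and $T$ has a cofinal subset of size $\mu$.

B) Let $X\subseteq\Lambda$, and let $X'\supseteq X$ be a linear order of size less than $\lambda$. Suppose that $|X'|<\mu$, or that every point of $X'\setminus X$ is below a point of $X$. Then $X'$ embeds into $\Lambda$ over $X$.

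C) Every order isomorphism between subsets of $\Lambda$ of size less than $\mu$ extends to an automorphism of $\Lambda$.

**Proof:** Clause (A) is clear. Suppose that $A<B$ are subsets of $\Lambda$ of size less than $\lambda$. If $B\neq\emptyset$, there is a point between them in the first summand that meets $B$. If $B=\emptyset$ and $|A|<\mu$, there is a point above $A$. This gives (B), by adding points one at a time. It also shows that each interval $(-\infty,m)$ is saturated of size $\lambda$, which gives (C). $\square$

### Clauses and codes

The following notions make sense for any set of coordinates.

**Definition 1.3:** A) A *stem* is a function $h:d^h\times\ell^h\to\kappa$, where $d^h$ is a set of fewer than $\kappa$ coordinates and $\ell^h<\kappa$. Both $d^h$ and the *length* $\ell^h$ are part of the data. We say that $x$ *passes* at time $i$ if $h(x,i)=0$, and otherwise that $x$ *plays* $h(x,i)$. A stem $h'$ *extends* $h$ if $d^h\subseteq d^{h'}$, $\ell^h\le\ell^{h'}$ and $h\subseteq h'$.

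B) A *rule* is a sequence $R=\langle(J_i,R_i):i<\kappa\rangle$ such that:

1. $J_i$ is a set of fewer than $\kappa$ coordinates.
2. $R_i$ is a set of functions from $J_i\times(i+1)$ to $\kappa$, and contains every such function that vanishes on $J_i\times\{i\}$.

A function *obeys $R$ at time $i$* if its domain includes $J_i\times(i+1)$ and its restriction to this set is in $R_i$. The *conjunction* of fewer than $\kappa$ rules is formed, at each time $i$, by taking the union of the sets $J_i$ and requiring that all the rules be obeyed.

C) A *clause* is a pair $p=(s^p,R^p)$ consisting of a stem and a rule. We write $d^p,\ell^p,J^p_i$ for its components. Its *support* is $\operatorname{supp}(p)=d^p\cup\bigcup_iJ^p_i$.

D) A stem $h$ *follows* $p$ if it extends $s^p$ and obeys $R^p$ at all times in $[\ell^p,\ell^h)$. In this case we put $p[h]=(h,R^p)$. We use the same terminology for *histories*, which are defined on all coordinates and all times below $\kappa$.

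E) $q\le p$ means that $s^q$ follows $p$ and that, for every $i\ge\ell^q$, we have $J^q_i\supseteq J^p_i$ and every member of $R^q_i$ obeys $R^p$ at time $i$.

F) If $h$ follows each of fewer than $\kappa$ clauses, their *meet at $h$* has stem $h$ and the conjunction of their rules. It extends each of them.

G) A *code* is a sequence $c=\langle c(y):y<\kappa\rangle$ of sets of at most $\kappa$ clauses. Its support is the union of the supports of these clauses. For a history $g$, put
$$c[g]=\{y<\kappa: g\text{ follows some member of }c(y)\}.$$

**Observation 1.4:** A) A stem following $p$ can be padded with zeros to a stem following $p$ of any greater length below $\kappa$, using only new coordinates from $\operatorname{supp}(p)$. Its set of coordinates can also be enlarged freely.

B) If $q\le p$, then every stem or history following $q$ follows $p$. The relation $\le$ is transitive.

C) Suppose that a history $g$ follows $p$ and $q$. Put $\ell=\max(\ell^p,\ell^q)$ and $d=d^p\cup d^q\cup\bigcup_{i<\ell}(J^p_i\cup J^q_i)$. Then $g$ follows the meet of $p$ and $q$ at $g\restriction(d\times\ell)$. We call such a clause a *minimal meet* of $p$ and $q$. There are at most $\kappa$ of them, and they are supported in $\operatorname{supp}(p)\cup\operatorname{supp}(q)$. $\square$

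### Coordinates

**Definition 1.5:** By recursion on the rank $\gamma$ of $t\in T$, we define the set $L_t$ of *coordinates of level $t$*. Write $L_{<t}=\bigcup_{u<t}L_u$.

A *parameter for $t$* is a triple $\varphi=(n,\trianglelefteq,\langle b_\alpha:\alpha<\delta\rangle)$ such that:

1. $n\in\{0,1\}$. We call $n$ the *kind* of $\varphi$.
2. $\delta<\gamma^{\rm in}$, and $\trianglelefteq$ is a partial order on $\delta$.
3. Each $b_\alpha$ is a code supported in $L_{<t}$.

$L_t$ consists of all triples $x=(t,\varphi,\xi)$, where $\varphi=\varphi_x$ is a parameter for $t$ and $\xi<\lambda$. Let $L=\bigcup_tL_t$, so $|L|=\lambda$. The rank of $x$ and its location $\operatorname{loc}(x)$ are those of $t$.

A coordinate of kind $0$ is *plain* if $\delta=0$. It is a *dummy* if $\delta=1$ and $b_0(y)=\emptyset$ for all $y$.

**Definition 1.6:** A) $K\subseteq L$ is *closed* if for each $x\in K$, the codes in $\varphi_x$ are supported in $K$.

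B) An injection on coordinates acts on stems, clauses, codes and parameters by renaming. An *isomorphism* is a bijection $\pi$ between closed sets that preserves ranks and satisfies
$$\varphi_{\pi x}=\pi(\varphi_x),\qquad \operatorname{loc}(x)\le\operatorname{loc}(z)\iff\operatorname{loc}(\pi x)\le\operatorname{loc}(\pi z).$$
An *automorphism* is an isomorphism of $L$ onto itself.

**Observation 1.7:** The closure of a coordinate of rank $\gamma$ has size less than $\gamma^{\rm in}$, by induction on $\gamma$. Hence, if $\theta\in(\kappa,\rho]$ is an inaccessible limit of inaccessibles, the closure of fewer than $\theta$ coordinates of rank below $\theta$ again consists of fewer than $\theta$ coordinates of rank below $\theta$. $\square$

**Claim 1.8:** Let $\pi$ be an isomorphism whose domain $K_0$ has size less than $\mu$, and let $X\subseteq L$ have size less than $\lambda$.

A) Let $K\supseteq K_0$ be closed of size less than $\mu$. Let $\psi:\operatorname{loc}[K]\to\Lambda$ be an order embedding that extends the map induced by $\pi$. Then $\pi$ extends to an isomorphism with domain $K$ that induces $\psi$ and maps $K\setminus K_0$ outside $X$.

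B) If $Z\subseteq L$ has size less than $\mu$, then $\pi$ extends to an automorphism that maps $Z\setminus K_0$ outside $X$.

**Proof:** A) By recursion on rank, send $((m,\gamma),\varphi,\xi)\in K\setminus K_0$ to $((\psi(m),\gamma),\pi(\varphi),\xi')$. Choose the indices $\xi'$ so that the images are distinct and avoid $X\cup\pi[K_0]$.

B) By 1.2(C), the map induced on locations extends to an automorphism $\psi$ of $\Lambda$, which acts on $T$. By (A) we may assume that $Z\subseteq K_0$. We extend $\pi$ to $L_t$ by recursion on the rank of $t$. Once $\pi$ maps $L_{<t}$ onto $L_{<\psi t}$, it maps the parameters for $t$ bijectively to those for $\psi t$. For each parameter $\varphi$, extend the given partial map to a bijection from the $\lambda$ coordinates $(t,\varphi,\xi)$ onto the $\lambda$ coordinates $(\psi t,\pi(\varphi),\xi)$. $\square$

## 2. Fair clauses and the forcing

### The forcing notions

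Along with the final forcing we define an auxiliary forcing $\mathbb P^t$ for each level $t$. In $\mathbb P^t$, a coordinate outside $L_{<t}$ must pass whenever a rule looks at it.

**Definition 2.1:** Let $T^+=T\cup\{\infty\}$ and $L_{<\infty}=L$. For a clause $p$ and $t\in T^+$, obtain $p^t$ from $p$ by deleting from each $R_i^p$ the functions in which some member of $J^p_i\setminus L_{<t}$ plays at time $i$. Note that $p^t\le p$.

**Definition 2.2:** We define the following by recursion on the rank of $t$, treating $\infty$ last. Clauses (B)–(D) apply to $t\in T$ and $x\in L_t$.

A) $\mathbb P^t$ is the set of clauses $p$ such that $p=p^t$ and $p$ is fair to every member of $L_{<t}$. We write $G$ for the generic filter and $g$ for the union of its stems.

B) In the extension by $\mathbb P^t$, let $F_x$ be the $\kappa$-complete filter on $\kappa$ generated by the co-bounded sets and the following sets, where $\varphi_x=(n,\trianglelefteq,\langle b_\alpha:\alpha<\delta\rangle)$:

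1. If $n=0$, the sets $b_\alpha[g]$ for $\alpha<\delta$.
2. If $n=1$, the sets $\bigcup_{\alpha\in S}b_\alpha[g]$, for all $\trianglelefteq$-cofinal $S\subseteq\delta$ in the extension.

C) In the same extension, let $R$ be a rule and $0<y<\kappa$. Consider the function that agrees with $g$ before time $i$, and in which, at time $i$, $x$ plays $y$ and all other coordinates pass. We call it the *solo move* $y$ of $x$ at time $i$. Let $E_x(R)$ be the set of $y$ such that, for all sufficiently large $i<\kappa$, this solo move obeys $R$ at time $i$.

D) A clause $p$ is *fair to $x$* if, for every stem $h$ following $p$,
$$p[h]^t\in\mathbb P^t\qquad\text{and}\qquad p[h]^t\Vdash_{\mathbb P^t}E_x(R^p)\in F_x.$$

Finally, $\mathbb P=\mathbb P^\infty$. A *$\mathbb P$-code* is a code whose clauses belong to $\mathbb P$.

**Claim 2.3:** Let $t\in T^+$.

A) If $p$ is fair to $x$ and $h$ follows $p$, then $p[h]$ is fair to $x$. If $p$ is fair to $x\in L_{<t}$, so is $p^t$. In particular, if $p$ is fair to all of $L_{<t}$, then $p[h]^t\in\mathbb P^t$.

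B) Suppose that $t\in T$, $x\in L_t$, and $p$ is fair to all of $L_{<t}$. If $x$ is a dummy, or if $R^p$ allows every solo move of $x$, then $p$ is fair to $x$. The second case applies whenever $x\notin\operatorname{supp}(p)$.

C) If $h$ follows each of fewer than $\kappa$ members of $\mathbb P^t$, then their meet at $h$ belongs to $\mathbb P^t$.

D) $\mathbb P^t$ is $(<\kappa)$-directed closed and $\kappa^+$-c.c.

E) The generic $g$ is a history, and $G=\{p\in\mathbb P^t:g\text{ follows }p\}$.

**Proof:** We use induction on the rank of $t$.

A) A stem following $p[h]$ or $p^t$ also follows $p$. This gives the first assertion. If $x\in L_u$ and $u<t$, then $(p^t[h])^u=p[h]^u$, and $p^t$ allows the same solo moves of $x$ as $p$. This gives the second.

B) Use (A). In the first case $F_x$ is improper, and in the second case $E_x(R^p)=\kappa\setminus\{0\}$. In particular, the clause of length $0$ with empty support belongs to every $\mathbb P^t$.

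C) Let $q$ be the meet of the conditions $p_k$. Clearly $q=q^t$. We prove that $q$ is fair to $x\in L_u$, for $u<t$, by induction on rank. Let $h'$ follow $q$. By the induction hypothesis and (A), $q[h']^u\in\mathbb P^u$. This condition extends each $p_k[h']^u$, so it forces $E_x(R^{p_k})\in F_x$ for every $k$. By (D) for $u$, the cardinal $\kappa$ remains regular. Thus $E_x(R^q)=\bigcap_kE_x(R^{p_k})\in F_x$.

D) The union of the stems of a directed family of size less than $\kappa$ is a stem that follows every member of the family. So (C) gives a lower bound. Among $\kappa^+$ conditions, the $\Delta$-system lemma gives two whose stems have the same length and agree on their common domain. The union of these stems follows both conditions, so they are compatible.

E) By padding, $g$ is a history and follows every member of $G$. Conversely, if $g$ follows $p$, then $p$ is compatible with every member of $G$, by 1.4(C) and (C). Hence $p\in G$. $\square$

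By (D), all restrictions of $g$ to stems belong to the ground model. We shall use this without comment.

### Symmetry and transfer

**Claim 2.4:** A) Every automorphism $\pi$ of $L$ induces an automorphism of $\mathbb P$, which sends the name of $c[g]$ to the name of $(\pi c)[g]$.

B) Every permutation $\pi$ of $L$ that fixes $L_{<t}$ pointwise maps $\mathbb P^t$ onto itself.

C) $\mathbb P$ is weakly homogeneous.

**Proof:** We prove (B), and the statement that an automorphism maps $\mathbb P^t$ onto $\mathbb P^{\pi t}$, by induction on the rank of $t$. Let $x\in L_u$ with $u<t$, and let $u'$ be the level of $\pi x$. In either case $\pi$ maps $L_{<u}$ onto $L_{<u'}$ and $\mathbb P^u$ onto $\mathbb P^{u'}$, and $\varphi_{\pi x}=\pi(\varphi_x)$.

If $G\subseteq\mathbb P^u$ is generic, then $\pi[G]$ generates the same extension, and its history is obtained by renaming $g$. The objects $F_x$ and $E_x(R)$ computed from $G$ equal the objects $F_{\pi x}$ and $E_{\pi x}(\pi R)$ computed from $\pi[G]$. Therefore $p$ is fair to $x$ if and only if $\pi p$ is fair to $\pi x$. This proves (A) and (B).

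For (C), let $p,q\in\mathbb P$. By 1.8(B), some automorphism $\pi$ moves $\operatorname{supp}(p)$ off $\operatorname{supp}(q)$. Pad the stems of $\pi p$ and $q$ to a common length. Their union follows both conditions. $\square$

The next claim lets us use in $\mathbb P^t$ what we know about $\mathbb P$.

**Claim 2.5:** Let $t\in T$, and let $\mathcal Q\subseteq\mathbb P^t$ have size less than $\lambda$. There is a map $q\mapsto\tilde q$ from $\mathcal Q$ into $\mathbb P$ such that:

1. Every member of $\operatorname{supp}(\tilde q)\setminus L_{<t}$ has rank $\kappa$.
2. Let $q_k\in\mathcal Q$, and let $r_k\in\mathbb P$ be supported in $L_{<t}$, for $k<k^*<\kappa$. If the $\tilde q_k$ and the $r_k$ have a common extension in $\mathbb P$, then the $q_k$ and the $r_k$ have a common extension in $\mathbb P^t$.

In particular, a predense subset of $\mathbb P$ that is supported in $L_{<t}$ is a predense subset of $\mathbb P^t$.

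**Proof:** Let $m$ be above the location of $t$. There are $\lambda$ dummies of level $(m,\kappa)$, and none is in $L_{<t}$. Choose a permutation $\pi$ of $L$ that fixes $L_{<t}$ pointwise and maps $\operatorname{supp}(q)\setminus L_{<t}$ into these dummies for all $q\in\mathcal Q$. Put $\tilde q=\pi q$.

By 2.4(B), $\tilde q$ is fair to all of $L_{<t}$. Every other coordinate is a dummy or lies outside its support. So $\tilde q\in\mathbb P$, by 2.3(B) and induction on rank.

For (2), note that $r_k\in\mathbb P^t$ and $\pi r_k=r_k$. If $h$ follows all the $\tilde q_k$ and $r_k$, then $\pi^{-1}h$ follows all the $q_k$ and $r_k$. Now apply 2.3(C). $\square$

**Claim 2.6:** Every $D\subseteq\mathbb P$ has a subset $D'$ of size at most $\kappa$ such that, for all $t\in T^+$, $\mathbb P^t$ forces: if $g$ follows a member of $D$, then $g$ follows a member of $D'$.

**Proof:** Take an elementary submodel $\mathcal M$ of a large $H(\chi)$, of size $\kappa$ and closed under sequences of length less than $\kappa$, with $\kappa\cup\{\kappa,L,D\}\subseteq\mathcal M$. Put $D'=D\cap\mathcal M$.

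Suppose that $q\in\mathbb P^t$ forces that $g$ follows $r\in D$. After padding $q$, we may assume that $s^q$ follows $r$. The restriction $h_0$ of $s^q$ to $(d^q\cap\mathcal M)\times\ell^q$ belongs to $\mathcal M$. By elementarity, $h_0$ has an extension $h_1\in\mathcal M$ of the same length that follows some $r'\in D'$. Since $d^{h_1}\subseteq\mathcal M$, the union $h=s^q\cup h_1$ is a stem. The meet of $q$ and $r'[h]^t$ at $h$ belongs to $\mathbb P^t$ and forces that $g$ follows $r'$. $\square$

In particular, every $\mathbb P$-name for a subset of $\kappa$ is forced to equal $c[g]$ for some $\mathbb P$-code $c$.

### Moves and promises

In the extension by $\mathbb P$, let $Y_x=\{g(x,i):i<\kappa\}\setminus\{0\}$ be the set of values played by $x$.

**Claim 2.7:** Let $x\in L_t$. If $\mathbb P^t$ forces that $F_x$ is proper, then $\mathbb P$ forces that $Y_x$ is unbounded in $\kappa$.

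**Proof:** Let $p\in\mathbb P$ and $\xi<\kappa$. By fairness, $p^t$ forces that $E_x(R^p)$ is unbounded. Choose $q\le p^t$ in $\mathbb P^t$, $y>\xi$ and $i_0$ such that $q$ forces the solo move $y$ of $x$ to obey $R^p$ at every time $i\ge i_0$. Pad $q$ so that $i=\ell^q\ge i_0$ and $J_i^p\cup\{x\}\subseteq d^q$. Extend $s^q$ by one step, in which $x$ plays $y$ and the other coordinates pass. The resulting stem $h$ follows $p$, and $p[h]$ forces $y\in Y_x$. $\square$

The following is the main property of the forcing. The code in it may involve coordinates of arbitrarily large rank.

**Claim 2.8:** Suppose that:

a. $x\in L_t$ and $p\in\mathbb P$.

b. $c$ is a $\mathbb P$-code whose support contains neither $x$ nor a coordinate of level above $t$.

c. $p[h]^t\Vdash_{\mathbb P^t}c[g]\in F_x$ for every stem $h$ following $p$.

Then some $p'\le p$ in $\mathbb P$ forces the following: whenever $x$ plays $y$ at a time $i\ge\ell^p$, there is $r\in c(y)\cap G$ with $\ell^r\le i$. In particular, $p'\Vdash Y_x\subseteq^*c[g]$.

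**Proof:** We add a rule $R^*$ which lets $x$ play $y$ only when a member of $c(y)$ has been followed so far, and then requires that member to be followed forever.

Enumerate $\bigcup_yc(y)$ as $\langle r_j:j<j^*\rangle$, where $j^*\le\kappa$. Put
$$C_i=\{r_j:j<\min(i,j^*),\ \ell^{r_j}\le i\},\qquad J_i=\{x\}\cup\bigcup\{d^r\cup J^r_{i'}:r\in C_i,\ i'\le i\}.$$
These sets increase with $i$ and have size less than $\kappa$.

Suppose that the domain of $v$ includes $J_i\times(i+1)$, and that in $v$ the coordinate $x$ plays $y$ at time $i\ge\ell^p$. The *witness* of this move is the first $r\in C_i\cap c(y)$ such that $v\restriction(J_i\times i)$ follows $r$, if there is one. Let $R_i^*$ consist of the functions $v:J_i\times(i+1)\to\kappa$ such that:

1. If $i\ge\ell^p$ and $x$ plays at time $i$, then this move has a witness.
2. If $r$ is the witness of a move made at a time in $[\ell^p,i]$, then $v$ obeys $R^r$ at time $i$.

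Both requirements hold if all coordinates pass at time $i$, so $R^*$ is a rule. Let $p'$ have stem $s^p$ and the conjunction of $R^p$ and $R^*$ as its rule. A history following $p'$ follows every witness. So $p'$ is as required, provided that $p'\in\mathbb P$.

We prove that $p'$ is fair to $z\in L_u$ by induction on rank. Let $h$ follow $p'$. By the induction hypothesis, $p'[h]^u\in\mathbb P^u$. Work in an extension by a generic $G\subseteq\mathbb P^u$ containing this condition. Then $p[h]^u\in G$, so $E_z(R^p)\in F_z$. It remains to prove that $E_z(R^*)\in F_z$.

*Case 1: $z=x$.* Let $0<y\in c[g]$, and let $r\in c(y)$ be followed by $g$. For all large $i$ we have $r\in C_i$, so the solo move $y$ of $x$ at time $i$ satisfies (1). It satisfies (2) because $x\notin\operatorname{supp}(c)$. Thus $E_x(R^*)\supseteq c[g]\setminus\{0\}$, and assumption (c) applies.

*Case 2: $z\ne x$ and $z\notin\operatorname{supp}(c)$.* Then $R^*$ allows every solo move of $z$.

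*Case 3: $z\in\operatorname{supp}(c)$.* By assumption (b), $x\notin L_{<u}$. Since $x\in J_i$ for all $i$, the coordinate $x$ passes in $g$ from time $\ell^h$ on. Hence the set $W$ of witnesses occurring in $g$ is determined by $h$ and has size less than $\kappa$. Moreover,
$$E_z(R^*)\supseteq\bigcap_{r\in W}E_z(R^r)\setminus\{0\}.$$
Let $r\in W$. By (2), both $h$ and $g$ follow $r$. Also $J_i^r\subseteq J_i$ for $i\ge\ell^h$, so $g$ follows $r[h]^u$. By 2.3(E), $r[h]^u\in G$. Since $r$ is fair to $z$, we get $E_z(R^r)\in F_z$. The filter is $\kappa$-complete, so $E_z(R^*)\in F_z$. $\square$

### The main result

**Main conclusion 2.9:** $\mathbb P$ preserves cofinalities, and forces that $\kappa$ is supercompact, $\mathfrak b(\kappa)=\rho$, $\mathfrak d(\kappa)=\mu$ and $\mathfrak a(\kappa)=2^\kappa=\lambda$.

**Proof:** The preservation statements follow from 2.3(D) and Hypothesis 1.0. There are $\lambda$ codes, so $2^\kappa\le\lambda$. The values of $\mathfrak b(\kappa)$ and $\mathfrak d(\kappa)$ are computed in 3.2. By 4.1 and 5.5, there is no mad family of size less than $\lambda$. None of those results uses the present conclusion. $\square$

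**Proof of Theorem B and Corollary C:** By Fact E(1),(2), Laver's preparation of $\kappa$ gives Hypothesis 1.0. Theorem B then follows from 2.9.

For the corollary, start with supercompact cardinals $\kappa<\rho$. Make $\kappa$ indestructible, make $\rho$ indestructible by a $(<\kappa)$-directed closed forcing, and add a Cohen subset of $\rho^{++}$. Both cardinals remain supercompact, and $2^{\rho^+}=\rho^{++}$. Apply Theorem B with $\mu=\rho^+$ and $\lambda=\rho^{++}$. $\square$

## 3. Dominating functions and pseudo-intersections

If $x$ is plain, then $F_x$ is the co-bounded filter. By 2.7 we may define, in the extension by $\mathbb P$,
$$f_x(\xi)=\min\{i:g(x,i)>\xi\}\qquad(\xi<\kappa).$$

Let $\dot f$ be a $\mathbb P$-name for a member of $\kappa^\kappa$. We say that $\dot f$ is *read in* $X\subseteq L$ if there is a $\mathbb P$-code $c$ supported in $X$ such that each $c(y)$ is a maximal antichain, and each $r\in c(y)$ forces $\dot f(y)<\ell^r$. By padding and the chain condition, every such name is read in a set of size at most $\kappa$.

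**Claim 3.1:** Let $t\in T$, let $\dot f$ be a name for a nondecreasing function that is read in $L_{<t}$, and let $x$ be plain.

A) If $x\in L_t$, then $\Vdash\dot f\le^*f_x$.

B) If $x\notin L_{<t}$, then $\Vdash f_x\not\le^*\dot f$.

**Proof:** Let $c$ witness that $\dot f$ is read in $L_{<t}$. By 2.5, each $c(y)$ is predense in $\mathbb P^t$.

A) $\mathbb P^t$ forces $c[g]=\kappa$, so 2.8 applies to every $p\in\mathbb P$. Work below the resulting $p'$. Let $\xi$ be above all values played by $x$ before time $\ell^p$. Put $i=f_x(\xi)$ and $y=g(x,i)$. Then $i\ge\ell^p$, so some $r\in c(y)\cap G$ has $\ell^r\le i$. Hence $f(\xi)\le f(y)<i=f_x(\xi)$.

B) Let $p\in\mathbb P$ and $\xi_0<\kappa$. By 2.3(B), the clause with empty stem, with $J_i=\{x\}$ for all $i$, and with no restrictions belongs to $\mathbb P$. Taking a meet with it, we may assume that $x\in d^p$ and $x\in J^p_i$ for all $i$.

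Choose $\xi\ge\xi_0$ above all values played by $x$ in $s^p$. By predensity, some stem $h$ follows $p^t$ and some $r\in c(\xi)$. In $h$, the coordinate $x$ passes from time $\ell^p$ on. So the meet of $p$ and $r$ at $h$ forces $f_x(\xi)\ge\ell^h\ge\ell^r>\dot f(\xi)$. $\square$

**Conclusion 3.2:** $\mathbb P$ forces $\mathfrak b(\kappa)=\rho$ and $\mathfrak d(\kappa)=\mu$.

**Proof:** It suffices to consider nondecreasing functions. Any fewer than $\rho$ names are read in a single $L_{<t}$, so $\mathfrak b(\kappa)\ge\rho$ by 3.1(A). Choosing a plain coordinate at each level in a cofinal subset of $T$ of size $\mu$ gives $\mathfrak d(\kappa)\le\mu$.

Choosing one plain coordinate of each rank gives an unbounded family, by 3.1(B). So $\mathfrak b(\kappa)\le\rho$. Finally, given fewer than $\mu$ names, there is $m\in\Lambda$ such that each of them is read in some $L_{<(m,\gamma)}$. If $x$ is plain and $\operatorname{loc}(x)>m$, none of them dominates $f_x$. So $\mathfrak d(\kappa)\ge\mu$. $\square$

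**Claim 3.3:** $\mathbb P$ forces the following. Suppose that $\delta<\rho$, $X_\alpha\subseteq\kappa$ for $\alpha<\delta$, and any fewer than $\kappa$ of these sets have unbounded intersection. Then there is an unbounded $Y\subseteq\kappa$ with $Y\subseteq^*X_\alpha$ for all $\alpha$.

**Proof:** By mixing names, we may assume that $X_\alpha=b_\alpha[g]$ for $\mathbb P$-codes $b_\alpha$, and that every condition forces the intersection property. Choose $t$ of rank at least $\delta$ such that all these codes are supported in $L_{<t}$. Let $x\in L_t$ be of kind $0$ with codes $\langle b_\alpha:\alpha<\delta\rangle$.

We check that $\mathbb P^t$ forces $F_x$ to be proper. Let $q\in\mathbb P^t$, $S\in[\delta]^{<\kappa}$ and $\xi<\kappa$, and take $\tilde q$ as in 2.5. By the intersection property and closure, there are $y>\xi$ and $r_\alpha\in b_\alpha(y)$, for $\alpha\in S$, such that $\tilde q$ and the $r_\alpha$ have a common extension in $\mathbb P$. By 2.5, an extension of $q$ in $\mathbb P^t$ forces $y\in\bigcap_{\alpha\in S}b_\alpha[g]$.

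Thus $Y_x$ is unbounded, by 2.7. For each $\alpha$, Claim 2.8 applies to $c=b_\alpha$ and every $p$. So $Y_x\subseteq^*X_\alpha$. $\square$

## 4. Almost disjoint families of size at least $\mu$

Suppose that some condition forces the existence of a mad family of size $\nu$. By 2.4(C), every condition does. So there are $\mathbb P$-codes $\langle a_\beta:\beta<\nu\rangle$ such that

$(*)_\nu$ $\quad\mathbb P$ forces that the sets $A_\beta=a_\beta[g]$, for $\beta<\nu$, enumerate a mad family without repetition.

**Claim 4.1:** $(*)_\nu$ fails if $\mu\le\nu<\lambda$.

**Proof:** Assume $(*)_\nu$. Let $K_\beta$ be the closure of $\operatorname{supp}(a_\beta)$, and put $M=\bigcup_\beta K_\beta$. Then $|K_\beta|<\rho$ and $|M|<\lambda$.

The isomorphism type of $(K_\beta,a_\beta)$ is coded by an element of $H(\rho)$, so there are at most $\rho$ types. Since $\nu>\rho$, there are $\rho$ indices with the same type. For these, enumerate $K_\beta=\{x^\beta_\zeta:\zeta<\zeta^*\}$ so that $x^\beta_\zeta\mapsto x^{\beta'}_\zeta$ is an isomorphism sending $a_\beta$ to $a_{\beta'}$.

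Color each pair $\beta<\beta'$ by recording, for every $\zeta$, whether $x^\beta_\zeta=x^{\beta'}_\zeta$ and how their locations compare. There are fewer than $\rho$ colors, and $\rho$ is weakly compact. After renumbering, we may assume that the indices $\alpha<\rho$ form a homogeneous set. Then for every $\zeta$:

1. $\langle x_\zeta^\alpha:\alpha<\rho\rangle$ is constant or injective.
2. $\langle\operatorname{loc}(x_\zeta^\alpha):\alpha<\rho\rangle$ is constant or strictly monotone.

Let $K_*$ be the set of values of the constant sequences in (1). This set is closed. Indeed, if $x\in K_*$ and $x^0_\zeta$ occurs in $\varphi_x$, then every $x^\alpha_\zeta$ occurs in $\varphi_x$. Fewer than $\rho$ coordinates occur there, so that sequence is constant.

Choose $m^+\in\Lambda$ above all the locations in (2), and let $X=\operatorname{loc}[M]\cup\{m^+\}$. Eventual comparison linearly preorders the sequences in (2) together with the constant sequences with values in $X$. By 1.2(B), there are $m_\zeta\in\Lambda$ such that:

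3. The $m_\zeta$ are ordered among themselves as the $\operatorname{loc}(x^0_\zeta)$ are.
4. For each $m\in X$, the point $m_\zeta$ compares with $m$ as $\operatorname{loc}(x^\alpha_\zeta)$ does for all large $\alpha<\rho$.

By 1.8(A), there is an isomorphism $x^0_\zeta\mapsto x^*_\zeta$ with domain $K_0$ that fixes $K_*$, maps $K_0\setminus K_*$ outside $M$, and satisfies $\operatorname{loc}(x^*_\zeta)=m_\zeta$. Let $a^*$ be the image of $a_0$.

Fix $\beta<\nu$. Since $|K_\beta|$ and $\zeta^*$ are less than $\rho$, we can choose $\alpha\ne\beta$ below $\rho$ so large that $K_\alpha\cap K_\beta\subseteq K_*$ and the comparisons in (4) have stabilized for all $\zeta$ and all $m\in\operatorname{loc}[K_\beta]$. The map that fixes $K_\beta$ and sends each $x^\alpha_\zeta$ to $x^*_\zeta$ is then an isomorphism. By 1.8(B), it extends to an automorphism, which fixes $a_\beta$ and sends $a_\alpha$ to $a^*$.

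By 2.4(A), $\mathbb P$ forces that $a^*[g]$ is unbounded and almost disjoint from $A_\beta$. This holds for every $\beta$, contradicting maximality. $\square$

## 5. Almost disjoint families of size less than $\mu$

Throughout this section we assume $(*)_\nu$, where $\kappa\le\nu<\mu$. We shall find a coordinate $x$ such that $Y_x$ contradicts maximality.

### An inseparable subfamily

For $\beta\ne\beta'$, fix a maximal antichain $W_{\beta\beta'}\subseteq\mathbb P$ such that each $w\in W_{\beta\beta'}$ forces $A_\beta\cap A_{\beta'}\subseteq\ell^w$. Let $M$ be the closure of the union of the supports of all the $a_\beta$ and all members of these antichains. Then $|M|<\mu$.

In the extension by $\mathbb P$, the co-bounded sets and the complements of the $A_\beta$ generate a proper $\kappa$-complete filter, because $\nu\ge\kappa$. The cardinal $\kappa$ is still supercompact there. So we can fix a name $\dot U$ for a $\kappa$-complete ultrafilter extending this filter.

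Let $\mathcal C$ be the set of $\mathbb P$-codes, and let $\sigma\in[\mathcal C]^{<\rho}$. By 3.3, in the extension some unbounded set is almost disjoint from every $c[g]\notin U$ with $c\in\sigma$. By maximality, it has unbounded intersection with some $A_\beta$. Hence we can fix a maximal antichain $\Delta_\sigma$ and a function $\beta_\sigma:\Delta_\sigma\to\nu$ such that, for $e\in\Delta_\sigma$ and $c\in\sigma$,
$$e\Vdash\ \text{“if }A_{\beta_\sigma(e)}\subseteq c[g]\text{, then }c[g]\in\dot U\text{”}.\tag{5.a}$$
In particular, $\beta_\sigma(e)\ne\beta$ whenever $a_\beta\in\sigma$.

Let $b_\sigma(y)$ be the set of minimal meets of a condition $e\in\Delta_\sigma$ with a member of $a_{\beta_\sigma(e)}(y)$. Then $b_\sigma$ is a $\mathbb P$-code. For the generic history $g$ of any $\mathbb P^t$,
$$y\in b_\sigma[g]\iff g\text{ follows some }e\in\Delta_\sigma\text{ with }y\in a_{\beta_\sigma(e)}[g].\tag{5.b}$$
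Thus in the extension by $\mathbb P$, we have $b_\sigma[g]=A_{\beta_\sigma(e)}$ for the unique $e\in\Delta_\sigma\cap G$.

Take a large regular $\chi$, and a model $\mathcal N\prec H(\chi)$ as in Fact E(3) that contains $\kappa,\rho,\mu,\lambda,\Lambda,L,\mathbb P,M$ and all the sequences just chosen. Bars denote images under its transitive collapse. Put
$$\theta=\mathcal N\cap\rho,\qquad N=M\cap\mathcal N,\qquad I=[\mathcal C]^{<\rho}\cap\mathcal N=[\mathcal C\cap\mathcal N]^{<\theta},$$
and order $I$ by inclusion.

**Observation 5.1:** A) $\theta>\kappa$ is an inaccessible limit of inaccessibles, and $|I|=\bar\lambda<\theta^{\rm in}$.

B) $N$ is closed, and all members of $L\cap\mathcal N$ have rank below $\theta$. If $\sigma\in I$ and $e\in\Delta_\sigma$, then $\operatorname{supp}(b_\sigma)\subseteq\mathcal N$, $\beta_\sigma(e)\in\mathcal N$ and $\operatorname{supp}(a_{\beta_\sigma(e)})\subseteq N$.

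C) $|N|,\theta<\bar\mu$, and $\Lambda\cap\mathcal N$ satisfies 1.2(B) with $\bar\mu,\bar\lambda$ in place of $\mu,\lambda$.

D) Any $\kappa$ members of $I$ have an upper bound in $I$, both in $V$ and in the extension by $\mathbb P$.

**Proof:** Clauses (A) and (C) follow by elementarity, since $H(\bar\chi)$ contains all subsets of its elements. For (B), note that every element of $\mathcal N$ of size less than $\rho$ is a subset of $\mathcal N$. Clause (D) follows from $\kappa<\theta$ and the chain condition. $\square$

**Claim 5.2:** Let $c_k$, for $k<k^*<\kappa$, be $\mathbb P$-codes supported on coordinates of rank below $\theta$. Then $\mathbb P$ forces: if each $c_k[g]$ includes $b_\sigma[g]$ for cofinally many $\sigma\in I$, then $\bigcap_kc_k[g]$ is unbounded.

**Proof:** Let $K$ be the closure of the union of the supports of the $c_k$. By 1.7, $K$ consists of fewer than $\theta$ coordinates of rank below $\theta$.

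We first copy $K$ into $\mathcal N$ over $N$. By 5.1(C), there is an order embedding $\psi:\operatorname{loc}[N\cup K]\to\Lambda\cap\mathcal N$ fixing $\operatorname{loc}[N]$. Use the recursion of 1.8(A) to build isomorphisms $\pi_i$, for $i<\kappa$, with domain $N\cup K$, such that:

1. $\pi_i$ fixes $N$ and induces $\psi$.
2. The sets $\pi_i[K\setminus N]$ are pairwise disjoint subsets of $\mathcal N$.

To see that the recursion can stay inside $\mathcal N$, consider a step at $z\in K\setminus N$. The new level belongs to $\mathcal N$. The parameter $\pi_i(\varphi_z)$ is built from fewer than $\theta$ coordinates in $\mathcal N$ and ordinals below $\theta$, so it belongs to $\mathcal N$ by closure. Finally, $\bar\lambda>\theta$ indices $\xi$ are available in $\mathcal N$.

By 1.8(B) and 2.4(A), each $\pi_ic_k$ is a $\mathbb P$-code. By closure it belongs to $\mathcal N$. Therefore
$$\sigma^*=\{\pi_ic_k:i<\kappa,\ k<k^*\}\in I.$$

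Suppose that the claim fails. By the closure of $\mathbb P$, we can find $q\in\mathbb P$, $\xi<\kappa$, sets $\sigma_k\supseteq\sigma^*$ in $I$, and $e_k\in\Delta_{\sigma_k}$ with $q\le e_k$, such that, writing $\beta_k=\beta_{\sigma_k}(e_k)$,
$$q\Vdash\ \text{“}A_{\beta_k}\subseteq c_k[g]\text{ for all }k\text{, and }\textstyle\bigcap_kc_k[g]\subseteq\xi\text{”}.$$

Using 1.8(B) recursively, extend the $\pi_i$ to automorphisms such that the sets $\pi_i[(K\cup\operatorname{supp}(q))\setminus N]$ are pairwise disjoint. Choose $i$ for which this set misses $d^q$. The stems of $q$ and $\pi_iq$ have the same length and agree on their common domain. So the two conditions have a common extension $q'$.

The automorphism $\pi_i$ fixes each $a_{\beta_k}$, by 5.1(B). Since $q'\le\pi_iq$, the condition $q'$ forces
$$A_{\beta_k}\subseteq(\pi_ic_k)[g]\text{ for all }k,\qquad\bigcap_k(\pi_ic_k)[g]\subseteq\xi.$$
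But $q'\le e_k$ and $\pi_ic_k\in\sigma_k$. By (5.a), $q'$ forces every $(\pi_ic_k)[g]$ into $\dot U$. This is impossible, since $\dot U$ is $\kappa$-complete and contains no bounded set. $\square$

### Destroying maximality

Choose $m\in\Lambda$ above $\operatorname{loc}[M]\cup(\Lambda\cap\mathcal N)$, and put $t=(m,\theta)$. By 5.1(A),(B), after identifying $I$ with an ordinal,
$$(1,\subseteq,\langle b_\sigma:\sigma\in I\rangle)$$
is a parameter for $t$. Fix $x\in L_t$ with this parameter. By the choice of $m$, the set $M$ contains neither $x$ nor a coordinate of level above $t$.

**Claim 5.3:** $\mathbb P^t$ forces that $F_x$ is proper.

**Proof:** Suppose that $q\in\mathbb P^t$ forces $\dot S_k$ to be cofinal in $I$, for $k<k^*$, where $0<k^*<\kappa$. Let $\xi<\kappa$. We must find $y>\xi$ and an extension of $q$ forcing $y\in\bigcup_{\sigma\in\dot S_k}b_\sigma[g]$ for all $k$.

For each $\sigma\in I$, choose $q_\sigma\le q$ in $\mathbb P^t$ and sets $\tau_k(\sigma)\supseteq\sigma$ in $I$ such that $q_\sigma\Vdash\tau_k(\sigma)\in\dot S_k$ for all $k$. Apply 2.5 to $\{q_\sigma:\sigma\in I\}$. The resulting conditions $\tilde q_\sigma\in\mathbb P$ are supported on coordinates of rank below $\theta$.

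There is a generic $G\subseteq\mathbb P$ for which $I_G=\{\sigma:\tilde q_\sigma\in G\}$ is cofinal in $I$. Otherwise, the chain condition and 5.1(D) would give a single $\sigma$ that is forced to have no superset in $I_G$, whereas $\tilde q_\sigma$ forces $\sigma\in I_G$.

In $V[G]$, let
$$Z_k=\bigcup_{\sigma\in I_G}b_{\tau_k(\sigma)}[g].$$
For each $y$, apply 2.6 in $V$ to the set of minimal meets of some $\tilde q_\sigma$ with a member of $b_{\tau_k(\sigma)}(y)$. This shows that $Z_k=c_k[g]$ for a $\mathbb P$-code $c_k$ supported on coordinates of rank below $\theta$. By 5.2, there is $y>\xi$ in every $Z_k$.

Choose $\sigma_k\in I_G$ and $r_k\in b_{\tau_k(\sigma_k)}(y)\cap G$. These sequences belong to $V$, and the $\tilde q_{\sigma_k}$ and $r_k$ have a common extension in $\mathbb P$. The $r_k$ are supported in $L_{<t}$. By 2.5, the $q_{\sigma_k}$ and $r_k$ have a common extension in $\mathbb P^t$, which is as required. $\square$

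**Claim 5.4:** For every $\beta<\nu$, $\mathbb P$ forces that $Y_x\cap A_\beta$ is bounded.

**Proof:** Let $D_y$ be the set of conditions of $\mathbb P$ that are supported in $M$ and force $y\notin A_\beta$. Let $c(y)=D_y'$ be given by 2.6. Then $c$ satisfies assumption (b) of 2.8, and $\mathbb P$ forces $c[g]\cap A_\beta=\emptyset$. It is enough to verify assumption (c) of 2.8 for a dense set of $p\in\mathbb P$.

For $\xi<\kappa$ and a history $g$, let $S_\xi[g]$ be the set of $\sigma\in I$ for which there are $e$ and $w$ such that:

1. $e\in\Delta_\sigma$ and $\beta'=\beta_\sigma(e)$ is different from $\beta$.
2. $w\in W_{\beta\beta'}$ and $\ell^e,\ell^w\le\xi$.
3. $g$ follows $e$ and $w$.

In the extension by $\mathbb P$, the set $\bigcup_\xi S_\xi[g]$ is cofinal in $I$. Indeed, it is all of $I$ if $\beta\notin\mathcal N$, and it contains every $\sigma\in I$ with $a_\beta\in\sigma$ if $\beta\in\mathcal N$. By 5.1(D), some $S_\xi[g]$ is cofinal. So there is a dense set of $p\in\mathbb P$ such that, for some $\xi\le\ell^p$,
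$$p\Vdash_{\mathbb P}S_\xi[g]\text{ is cofinal in }I.$$
Fix such $p$ and $\xi$, and let $h$ follow $p$.

*Step 1: $p[h]^t$ forces in $\mathbb P^t$ that $S_\xi[g]$ is cofinal.*

Let $q\le p[h]^t$ in $\mathbb P^t$, and let $\sigma_0\in I$. The stem $s^q$ follows $p$, so $p[s^q]$ is an extension of $p$ in $\mathbb P$. Hence there are $\sigma\supseteq\sigma_0$ in $I$, conditions $e,w$ satisfying (1) and (2), and a stem that follows $p[s^q]$, $e$ and $w$.

Cut this stem down to length $\ell^q$, keeping all its coordinates, and call the result $h'$. Since $\ell^e,\ell^w\le\xi\le\ell^q$, the stem $h'$ still follows $e$ and $w$. It extends $s^q$ and has the same length, so it also follows $q$. The meet of $q$, $e[h']^t$ and $w[h']^t$ at $h'$ belongs to $\mathbb P^t$ and forces $\sigma\in S_\xi[g]$.

*Step 2: $\mathbb P^t$ forces that $b_\sigma[g]\setminus\xi\subseteq c[g]$ for every $\sigma\in S_\xi[g]$.*

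Let $e,\beta',w$ witness that $\sigma\in S_\xi[g]$, and let $y\in b_\sigma[g]\setminus\xi$. Any two conditions of $\mathbb P$ followed by $g$ are compatible in $\mathbb P$, by 1.4(C) and 2.3(C). So $e$ is the only member of $\Delta_\sigma$ that $g$ follows. By (5.b), $g$ follows some $r\in a_{\beta'}(y)$.

Then $g$ follows a minimal meet of $r$ and $w$. This meet belongs to $\mathbb P$ and is supported in $M$. It forces $y\in A_{\beta'}$ and $A_\beta\cap A_{\beta'}\subseteq\xi$, so it belongs to $D_y$. By 2.6, $y\in c[g]$.

By the two steps and the definition of $F_x$, we have $p[h]^t\Vdash c[g]\in F_x$, as required. $\square$

**Conclusion 5.5:** $(*)_\nu$ fails if $\kappa\le\nu<\mu$.

**Proof:** By 5.3 and 2.7, $Y_x$ is forced to be unbounded. By 5.4, it is forced to be almost disjoint from every $A_\beta$. This contradicts maximality. $\square$
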